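\documentclass[a4paper,reqno,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\jt}{\langle t\rangle}

\begin{document}
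\title{Global Existence for Thin Vibrating Plates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct classical solutions of three-dimensional nonlinear elastodynamics in a thin infinite plate with free faces that exist for all positive times. Neither damping nor a null condition is assumed. Every scattering solution of the dynamic von K\'arm\'an equations, however large, is a limit of such solutions as the thickness $h$ tends to zero. The same holds for the linear Germain-Lagrange equation. The convergence is in the energy norm, and it is uniform for all times once the phase of the plate solution is corrected by the Rayleigh-Lamb dispersion relation. For a dense set of von K\'arm\'an scattering data the error is $O(h^\sigma)$ for any given $\sigma<1$. Without the correction, and for isotropic materials, plate theory describes these solutions precisely on time intervals of length $o(h^{-3})$ in the original time scale.
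\end{abstract}

\noindent{\bf Key words:} Nonlinear elastodynamics, global existence, von K\'arm\'an equations, dimension reduction, Lamb waves, scattering

\noindent{\bf AMS-Classification:} Primary: 74B20, Secondary: 35B40, 35L53, 35L72, 74K20

\section{Introduction}

This paper deals with two questions on the free vibrations of a thin hyperelastic plate. Can they stay smooth forever? And for how long does plate theory describe them?

We begin with the model. The plate occupies $\R^2\times(-\frac h2,\frac h2)$, has unit density and stored energy $W$, and its faces are free of traction. We rescale it to $\Omega=\R^2\times I$ with $I=(-\frac12,\frac12)$ and write $x=(x',x_3)$ and $\nabla_h=(\partial_1,\partial_2,\frac1h\partial_3)$. The time $t$ is $h$ times the physical time. Then the deformation $y$ solves
\begin{equation}\label{eq:3d}
\partial_t^2y-\frac1{h^2}\Div_hDW(\nabla_hy)=0\ \text{ in }\Omega,\qquad DW(\nabla_hy)e_3=0\ \text{ on }\partial\Omega .
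\end{equation}
The static limit theories were classified by Friesecke, James and M\"uller~\cite{FJM} according to the size of the energy. We consider energies of order $h^{4+2\theta}$ with $\theta\ge0$, which correspond to the exponent $\alpha=3+\theta$ in \cite{FJM,AMM1}. One then expects a deflection $h^{1+\theta}v$ and an in-plane displacement $h^{2+\theta}U$ of the mid-plane, where
\begin{equation}\label{eq:vK}
\begin{gathered}
\partial_t^2v+\tfrac1{12}\Div\Div\cC_2\nabla^2v=\lambda\Div(N\nabla v),\qquad \Div N=0,\\
N=\cC_2\big(\sym\nabla U+\tfrac\lambda2\nabla v\otimes\nabla v\big).
\end{gathered}
\end{equation}
Here $\cC_2$ is the plane stress elasticity tensor. For $\theta=0$ we put $\lambda=1$, which gives the von K\'arm\'an equations. For $\theta>0$ we put $\lambda=0$, which gives the Germain-Lagrange equation.

The closest earlier work is due to Abels, Mora and M\"uller. In~\cite{AMM1} they show that, for a periodic plate and well-prepared data, strong solutions exist on a bounded interval $[0,T]$ independent of $h$. For $\theta=0$ they need small data. For $0<\theta\le1$ and a particular $W$ they also prove a rate of convergence for suitably constructed initial values. In~\cite{AMM2} they show that weak solutions satisfying the energy inequality, if they exist, converge locally in time and along subsequences to solutions of \eqref{eq:vK}. Rods in the linear regime were treated by Abels and Ameismeier~\cite{AA1,AA2}. Convergence theorems in the spirit of \cite{AMM2} are known for shells~\cite{QY}, von K\'arm\'an rods~\cite{CS} and atomistic plates~\cite{BS}. In the static case Monneau~\cite{Monneau} found three-dimensional solutions near given small von K\'arm\'an solutions. None of these works yields smooth three-dimensional motions on an unbounded time interval.

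There is a good reason for this: \eqref{eq:3d} is quasilinear and hyperbolic. Even in $\R^3$, small solutions can blow up, as John~\cite{John} showed, and the global existence theorems of Sideris~\cite{Sideris} and Agemi~\cite{Agemi} require a null condition on $W$. In a plate, waves spread in two directions only, and the free faces carry surface waves. We know of no earlier construction of nontrivial global smooth motions of finite energy for \eqref{eq:3d}.

Our main result, Theorem~\ref{thm:main}, states that every \emph{dispersive} solution of \eqref{eq:vK} is a limit of classical solutions of \eqref{eq:3d} that exist on $[0,\infty)$. Essentially, dispersive means that the energy is finite and $\nabla v\in L^4((0,\infty)\times\R^2)$. This class is open, contains the solutions with small data, and contains a solution with any prescribed asymptotic state, of any size. The third and higher derivatives of $W$ are arbitrary. On the linear moduli we impose a convexity condition that all isotropic materials satisfy. The approximation is uniform on $[0,\infty)$ after a linear phase correction. Theorem~\ref{thm:scale} shows that the correction can be dropped for $t=o(h^{-2})$ and, for isotropic materials, not for longer.

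The scope of the result should be noted. The plate is infinite and unloaded, and the solutions are global in one direction of time. Their initial values are constructed from the limit solution, like a recovery sequence in $\Gamma$-convergence. Some selection of the initial values is unavoidable, cf.\ Remark~\ref{rem:main}. We do not know whether all large solutions of the von K\'arm\'an equations are dispersive.

We now outline the proof. We build an approximate solution and correct it by solving backwards from $t=\infty$. This is the usual approach to wave operators, see Ozawa~\cite{Ozawa} and, for wave equations, \cite{LS,Yu}. Flexural waves decay like $t^{-1}$, so the energy method loses a power of $t$ that depends on their amplitude. As in Grenier~\cite{Grenier}, the loss is compensated by an approximation of very high order. Three difficulties are specific to plates.

First, all estimates have to be uniform in $h$. We use as unknowns the mean displacements and the transverse strains. In these variables \eqref{eq:3d} depends regularly on $h$ and reduces to \eqref{eq:vK} at $h=0$.

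Second, the uniform Korn inequality on which \cite{AMM1} rests fails in an infinite plate: the energy does not control slowly varying rotations. We keep the scheme of \cite{AMM1,Koch}, that is, we differentiate tangentially and in time and recover normal derivatives from the equation. We supplement it by an estimate for the fourth root of the linear elasticity operator on the lower part of its spectrum. This controls the rotations without any loss in $t$.

Third, flexural waves excite in-plane waves, which have speed of order $h^{-1}$ and in general decay too slowly. We expand in the harmonics of one phase, as is done for Klein-Gordon equations in \cite[Chapter~VII]{Hormander}. The non-oscillating term solves a wave equation with speed of order $h^{-1}$. We take the solution that does not radiate at $t=\infty$ and show that it decays like its source, uniformly in $h$.

Section~\ref{sec:prelim} introduces the new variables, the flexural Lamb waves and the scattering theory of \eqref{eq:vK}. The main theorem is stated in Section~\ref{sec:main} and proved in Sections~\ref{sec:remainder}--\ref{sec:matching}. Section~\ref{sec:scale} determines the time scale on which uncorrected plate theory is valid. The appendix recalls the local existence theorem that we use.

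\section{Notation and Preliminaries}\label{sec:prelim}

The operators $\nabla$, $\Div$, $\Delta$ without index act in $x'$ only. We put $z=(t,x')$ and $\jt=1+t$. For $u\in\R^3$ let $u'=(u_1,u_2)$, and for $F\in\R^{3\times3}$ let $F''$ be the upper left $2\times2$ block. The norm and inner product of $L^2(\Omega)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. Functions of $x'$ are regarded as functions on $\Omega$. At a fixed time we use
\[
|f|_k=\sum_{|\gamma|\le k}\|\partial_z^\gamma f\|,\qquad
\|f\|_k=\sum_{|\gamma|\le k}\|\partial_{t,x}^\gamma f\|,\qquad
\|f\|_{k,\infty}=\sum_{|\gamma|\le k}\|\partial_{t,x}^\gamma f\|_{L^\infty(\Omega)} .
\]
Thus $\|f\|_{k,\infty}\le C\|f\|_{k+2}$. The unitary Fourier transform in $x'$ is $\hat f(\xi)$. A function of $\xi$ and the associated Fourier multiplier are denoted by the same letter. A multiplier has \emph{order zero} if it is smooth on $\R^2\setminus\{0\}$ and homogeneous of degree zero. Splitting into low and high frequencies gives
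\begin{equation}\label{eq:low}
\||\nabla|^{-\beta}f\|_{L^2(\R^2)}\le C\|f\|_{L^1(\R^2)}^\beta\|f\|_{L^2(\R^2)}^{1-\beta},\qquad0<\beta<1 .
\end{equation}

\paragraph{The material.}
We assume that $W$ is frame invariant and smooth near $SO(3)$, that $W(\Id)=0$ and $DW(\Id)=0$, and that $Q_3(F)=D^2W(\Id)(F,F)=\cC_3F:F$ is positive definite on symmetric matrices. For $A\in\R^{2\times2}_{\sym}$ let $\cE A$ minimize $Q_3$ among the symmetric $F$ with $F''=A$. It is characterized by $(\cC_3\cE A)e_3=0$. We put $\cC_2A=(\cC_3\cE A)''$ and $Q_2(A)=\cC_2A:A=Q_3(\cE A)$. The dispersion relation of \eqref{eq:vK} is
\[
\omega_0(\xi)=\big(\tfrac1{12}Q_2(\xi\otimes\xi)\big)^{1/2}.
\]
Throughout the paper we assume that
\begin{equation}\label{eq:convex}
D^2\omega_0(\xi)\ \text{ is positive definite for all }\xi\ne0 .
\end{equation}
This is an open condition on $Q_3$. It holds if $Q_3$ is isotropic, since then $\omega_0=c|\xi|^2$.

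\paragraph{The scaled equation.}
Fix $\theta\ge0$. Put $\theta_*=1$ if $\theta=0$ and $\theta_*=\min(\theta,1)$ otherwise. We write $y=(x',hx_3)+h^{1+\theta}u$ and
\[
a_h(u)=\tfrac1h\sym\nabla_hu,\qquad \cD_hu=(a_h(u),\nabla_hu),\qquad Y_hu=(\partial_tu,\cD_hu).
\]
So $\cD_hu$ takes values in $\mathbb M=\R^{3\times3}_{\sym}\times\R^{3\times3}$. By frame invariance $W(F)=\widehat W(\frac12(F^TF-\Id))$, where $\widehat W$ is smooth near $0$ and $\widehat W(E)=\frac12Q_3(E)+O(|E|^3)$. For $(a,G)\in\mathbb M$ let
\[
\Phi_h(a,G)=h^{-4-2\theta}\,\widehat W\big(h^{2+\theta}(a+\tfrac12h^\theta G^TG)\big),\qquad
\Phi_0(a,G)=\tfrac12Q_3\big(a+\tfrac\lambda2G^TG\big).
\]
Then \eqref{eq:3d}, including the boundary condition, is equivalent to
\begin{equation}\label{eq:weak}
(\partial_t^2u,\varphi)+(D\Phi_h(\cD_hu),\cD_h\varphi)=0\qquad\text{for all }\varphi\in C_c^\infty(\overline\Omega)^3 .
\end{equation}
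We have $D\Phi_h(0)=0$ and $D^2\Phi_h(0)(a,G)=(\cC_3a,0)$. For every $R$ and all sufficiently small $h$, direct differentiation gives
\begin{gather}
\|\Phi_h-\Phi_0\|_{C^k(\{|P|\le R\})}\le C_{k,R}\,h^{\theta_*},\label{eq:Phi}\\
D^2\Phi_h(P)\big((a,G),(a,G)\big)\ge c_0|a|^2-C_R|P||G|^2\qquad\text{for }|P|\le R,\label{eq:coercive}
\end{gather}
with $c_0>0$. For $g=(g_1,g_2)\in\mathbb M$ we put $\pi_hg=g_1+hg_2$, so that $g\cdot\cD_h\varphi=\frac1h\pi_hg:\nabla_h\varphi$.

\paragraph{Plate variables.}
Let $J$ denote the primitive in $x_3$ with mean value zero on $I$, so that $J1=x_3$. Consider $q=(v,U,d)$, where $v\in\R$ and $U\in\R^2$ depend on $z$, and $d\in\R^3$ depends on $(z,x_3)$. We define $u=L_hq$ by
\begin{equation}\label{eq:L}
u_3=v+h^2Jd_3,\qquad u'=hU-hJ\nabla u_3+2h^2Jd' .
\end{equation}
Then
\begin{equation}\label{eq:strain}
\begin{gathered}
a_h(u)e_3=d,\qquad (\nabla_hu)e_3=(2hd'-\nabla u_3,\,hd_3),\\
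a_h(u)''=\sym\nabla U-x_3\nabla^2v+2hJ\sym\nabla d'-h^2J^2\nabla^2d_3 .
\end{gathered}
\end{equation}
For $h>0$ this is only a change of variables, with inverse $v=\int_Iu_3$, $U=\frac1h\int_Iu'$, $d=a_h(u)e_3$. It gives the following substitute for Korn's inequality.

\begin{lemma}\label{lem:Korn}
Let $\ell(\xi)=|\xi|/(1+h|\xi|)$. For $0<h\le1$ and $u\in H^1(\Omega)^3$,
\begin{equation}\label{eq:Korn1}
\|\ell^2u\|\le C\|a_h(u)\|,\qquad \|\nabla_hu\|\le C\big(h\|a_h(u)\|+\|\ell u\|\big).
\end{equation}
In particular,
\begin{equation}\label{eq:Korn2}
\|\nabla_hu\|^2\le C\big(h^2\|a_h(u)\|^2+\|u\|\,\|a_h(u)\|\big).
\end{equation}
The same holds on $\Omega_L=(\R/2L\mathbb Z)^2\times I$, uniformly in $L\ge1$.
\end{lemma}
\begin{proof}
Write $a=a_h(u)$ and fix $\xi$. Multiplying the formula for $a''$ by $x_3$ and integrating, we get $|\xi|^2|\hat v|\le C(1+h|\xi|)^2\|\hat a\|_{L^2(I)}$. Moreover $|\xi||\hat u'|\le Ch|\hat a''|$. Since $\ell\le\min(|\xi|,h^{-1})$, the first inequality follows from \eqref{eq:L}.

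For the part of $u$ with $h|\xi|\le1$, the second inequality follows from the pointwise bound $|\nabla_hu|\le C(h|a|+|\nabla u|)$. For the other part we use $\|\nabla_hu\|\le C(h\|a\|+h^{-1}\|u\|)$. This is Korn's second inequality, summed over boxes of side comparable to $h$ in the unscaled plate. Finally, $\|\ell u\|^2\le\|u\|\|\ell^2u\|$ gives \eqref{eq:Korn2}.
\end{proof}

The operators $L_h$ and $B_h:=\cD_hL_h$ are polynomial in $h$, so they are defined for $h=0$ too. We put
\[
Y_hq=(\partial_tL_hq,B_hq),\qquad \cJ_hq=(\partial_tv,\nabla v,h\partial_tU,\nabla U,d).
\]
One obtains $Y_hq$ from $\cJ_hq$ by a differential operator of order two in $z$ whose coefficients are polynomials in $h$ and $J$. Hence
\begin{equation}\label{eq:YJ}
\begin{gathered}
\|Y_hq\|_k\le C\|\cJ_hq\|_{k+2},\qquad \|Y_hq\|_{k,\infty}\le C\|\cJ_hq\|_{k+2,\infty},\\
\|Y_hq-Y_0\bar q\|_k\le C\|\cJ_hq-\cJ_0\bar q\|_{k+2}+Ch\|\cJ_0\bar q\|_{k+2}.
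\end{gathered}
\end{equation}
For $u=L_hq$ and $\varphi=L_hp$ the left-hand side of \eqref{eq:weak} equals $(\rho_h(q),p)$, with the \emph{residual}
\[
\rho_h(q)=(\rho_v,\rho_U,\rho_d)=L_h^*\partial_t^2L_hq+B_h^*D\Phi_h(B_hq).
\]
Since $B_h$ involves $v$ and $U$ only through their gradients, the $v$- and $U$-components of $B_h^*g$ are always divergences. In particular,
\begin{equation}\label{eq:rhoU}
\rho_U=h^2\partial_t^2U-\Div\Sigma,\qquad \Sigma=\int_I\big(\pi_hD\Phi_h(B_hq)\big)''\,dx_3 .
\end{equation}
If $\rho_U=h\tilde f+\Div\tilde g$ with $\tilde f,\tilde g$ independent of $x_3$, we call $(\rho_v,\tilde f,\tilde g,\rho_d)$ a \emph{representation} of the residual.

\begin{lemma}\label{lem:rep}
\begin{enumerate}
\item Let $h>0$. Given a representation of $\rho_h(q)$, the left-hand side of \eqref{eq:weak} for $u=L_hq$ equals $(f,\varphi)+(g,\cD_h\varphi)$, where $\|(f,g)\|_k\le C\|(\rho_v,\tilde f,\tilde g,\rho_d)\|_k$ for all $k$.
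\item Let $\rho_0(\bar q)=0$ and $\|\cJ_hq\|_{k+4}+\|\cJ_0\bar q\|_{k+4}\le R$. Then for small $h$ the residual $\rho_h(q)$ has a representation whose norm $\|\cdot\|_k$ is at most $C_{k,R}(h^{\theta_*}+\|\cJ_hq-\cJ_0\bar q\|_{k+4})$.
\end{enumerate}
\end{lemma}
\begin{proof}
With $p=L_h^{-1}\varphi$ we have
\[
(\rho_h(q),p)=(\rho_v,\varphi_3)+(\tilde f,\varphi')-(\tilde g,\nabla p_U)+(\rho_d,a_h(\varphi)e_3).
\]
Here $\nabla p_U$ is obtained from $\sym\nabla p_U=\int_Ia_h(\varphi)''\,dx_3$ by a multiplier of order zero. This proves the first part. For the second take $\tilde f=h\partial_t^2U$ and $\tilde g=-\nabla\Delta^{-1}\Div\Sigma$. The same choice for $h=0$ and $\bar q$ gives the zero representation. Subtract the two and use \eqref{eq:Phi}, \eqref{eq:YJ} and the product estimate for $\|\cdot\|_{k+2}$.
\end{proof}

At $h=0$ we have $L_0q=ve_3$ and $B_0q=(a,G)$, where $a''=\sym\nabla U-x_3\nabla^2v$, $ae_3=d$ and
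\begin{equation}\label{eq:G}
G=e_3\otimes(\nabla v,0)-(\nabla v,0)\otimes e_3 .
\end{equation}
With $E=a+\frac\lambda2G^TG$ and $S=\cC_3E$, the residual $\rho_0(q)$ is
\begin{equation}\label{eq:rho0}
\begin{gathered}
\rho_d=(2S_{13},2S_{23},S_{33}),\qquad \rho_U=-\Div\int_IS''\,dx_3,\\
\rho_v=\partial_t^2v-\Div\Div\int_Ix_3S''\,dx_3-\lambda\Div\int_I(S''\nabla v+S_{33}\nabla v)\,dx_3 .
\end{gathered}
\end{equation}
The difference $E-\cE E''$ is an injective linear function of $\rho_d$. Therefore $\rho_0(q)=0$ if and only if $d$ is determined by $E=\cE E''$ and $(v,U)$ solves \eqref{eq:vK}.

\paragraph{Flexural Lamb waves.}
We extend $Q_3$ to a Hermitian form. For $h>0$ the lowest frequency $\omega_h(\xi)\ge0$ of the linearized three-dimensional problem is given by
\[
\omega_h(\xi)^2=\min\Big\{\int_IQ_3\big(a_h(e^{ix'\cdot\xi}u)\big)\,dx_3:\ u\in H^1(I;\C^3),\ \int_I|u|^2\,dx_3=1\Big\}.
\]
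For $\zeta=(\zeta_0,\xi)$ let $\cL_h(\zeta)$ be the symbol of the linear part of $\rho_h$, obtained by replacing $\partial_z$ by $i\zeta$. It is polynomial in $(h,\zeta)$ and bounded on each space $\cH^j=\C\times\C^2\times H^j(I;\C^3)$. On $\cH^0$ it is Hermitian, with
\begin{equation}\label{eq:form}
\langle\cL_h(\zeta)q,q\rangle=\int_I\big(Q_3(a)-\zeta_0^2|u|^2\big)\,dx_3 ,
\end{equation}
where $u$ and $a$ are given by \eqref{eq:L}, \eqref{eq:strain} with $i\xi$ in place of $\nabla$. Let $e_v=(1,0,0)\in\cH^0$.

\begin{lemma}\label{lem:Lamb}
For $\zeta$ in a compact subset of $\R\times(\R^2\setminus\{0\})$ and small $|h|$, there are a real number $s_h(\zeta)$, a vector $r_h(\zeta)$ with $v$-component $1$, and an operator $\cR_h(\zeta)$ such that
\begin{equation}\label{eq:Schur}
\cL_hr_h=s_he_v,\qquad \cL_h\cR_h\rho=\rho-\langle\rho,r_h\rangle e_v\quad\text{for all }\rho\in\cH^0 .
\end{equation}
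They are smooth in $(h,\zeta)$, with $r_h\in\cH^j$ and $\cR_h$ bounded on $\cH^j$ for every $j$, and $s_0=\omega_0(\xi)^2-\zeta_0^2$. For $\xi$ in a compact subset of $\R^2\setminus\{0\}$, the function $\omega_h(\xi)$ extends smoothly to small $|h|$, is even in $h$, and satisfies $s_h(\pm\omega_h(\xi),\xi)=0$. Moreover,
\begin{equation}\label{eq:omega}
|\omega_h(\xi)-\omega_0(\xi)|\le Ch^2|\xi|^4\qquad\text{for all }h>0,\ \xi\in\R^2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $\cH'=\{v=0\}\subset\cH^0$. For $h=0$ the form \eqref{eq:form} is at least $c(|\xi|^2|U|^2+\|d\|^2_{L^2(I)})$ on $\cH'$. So it is coercive on $\cH'$ for small $|h|$. Let $r_h$ be its minimizer on $e_v+\cH'$ and $s_h$ the minimum. Let $\cR_h\rho\in\cH'$ solve $\cL_h\cR_h\rho-\rho\perp\cH'$. The first identity in \eqref{eq:Schur} is then clear, and the second follows by pairing with $r_h$. For $h=0$, minimizing over $d$ and then over $U$ gives the formula for $s_0$.

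The $d$-component of $\cL_hq$ is an invertible constant matrix times $d$, plus polynomials in $x_3$, plus terms in which $J$ or $J^*$ acts on $d$. As $J$ and $J^*$ gain one derivative, the compression of $\cL_h$ to $\cH'$ is also invertible on $\cH'\cap\cH^j$. This gives the regularity statements.

By the implicit function theorem, $s_h(\cdot,\xi)$ has a zero near $\omega_0(\xi)$ that is smooth in $(h,\xi)$. At this zero the form \eqref{eq:form} is nonnegative and vanishes at $r_h$. For $h>0$ the map $q\mapsto u$ is a bijection from $\cH^0$ onto $H^1(I;\C^3)$, so the zero is $\omega_h(\xi)$. The substitution $(h,\xi,U)\mapsto(-h,-\xi,-U)$ leaves $u$ and $a$ unchanged, and complex conjugation replaces $\xi$ by $-\xi$. Hence $s_h$ and $\omega_h$ are even in $h$.

For $|\xi|=1$ and small $h$ this proves \eqref{eq:omega}. Since $\omega_h(\xi)=h^{-2}\omega_1(h\xi)$, we get \eqref{eq:omega} whenever $h|\xi|$ is small. In the remaining case use $\omega_h(\xi)\le C|\xi|/h$, which follows by taking $u$ constant.
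\end{proof}

\paragraph{Dispersive solutions of the plate equations.}
The equation $\Div N=0$ has exactly one solution $\nabla U\in L^2$. Both $\nabla U$ and $N$ are obtained from $\lambda\nabla v\otimes\nabla v$ by multipliers of order zero, and we write $N=N(\nabla v)$. For $\eta=\omega_0^{1/2}v+i\omega_0^{-1/2}\partial_tv$ the system \eqref{eq:vK} becomes
\begin{equation}\label{eq:eta}
\partial_t\eta+i\omega_0\eta=\cN(\eta):=i\lambda\omega_0^{-1/2}\Div\big(N(\nabla v)\nabla v\big),\qquad\nabla v=\nabla\omega_0^{-1/2}\re\eta .
\end{equation}
Note that $\eta\in H^1(\R^2)$ means $\nabla v\in H^1$ and $\partial_tv\in L^2\cap\dot H^{-1}$. We call a solution of \eqref{eq:eta} \emph{dispersive} if
\[
\eta\in C([0,\infty);H^1(\R^2))\cap L^4((0,\infty)\times\R^2).
\]
On a time interval we use the spaces $X^k=L^\infty_tH^k\cap L^4_tW^{k,4}$.

\begin{lemma}\label{lem:vK}
\begin{enumerate}
\item Every dispersive solution has a final state $\eta_+=\lim_{t\to\infty}e^{it\omega_0}\eta(t)$ in $H^1$.
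\item Every $\eta_+\in H^1$ is the final state of exactly one dispersive solution, and $\eta_+\mapsto\eta$ is continuous from $H^1$ to $L^\infty(0,\infty;H^1)$. If $\eta_+\in H^k$, then $\eta\in X^k(0,\infty)$.
\item The initial values of dispersive solutions form an open subset of $H^1$. It contains all $\eta(0)\in H^1$ with sufficiently small $L^2$-norm, and it is all of $H^1$ if $\lambda=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The argument is the standard one for the cubic Schr\"odinger equation in the plane, cf.~\cite{Cazenave}. By \eqref{eq:convex}, stationary phase and scaling, the kernel of $e^{-it\omega_0}$ localized to any dyadic annulus is bounded by $C/|t|$. The Strichartz estimates \cite{KT} and Littlewood-Paley theory then give
\begin{equation}\label{eq:Str}
\|\eta\|_{X^k}\le C\big(\|\eta(t_0)\|_{H^k}+\|\partial_t\eta+i\omega_0\eta\|_{L^{4/3}_tW^{k,4/3}}\big).
\end{equation}
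Here $t_0=\infty$ is allowed, with $\eta_+$ in place of $\eta(t_0)$. The nonlinearity comes from a real trilinear map built from products and multipliers of order zero. Hence
\begin{equation}\label{eq:tri}
\|\cN(\eta_1,\eta_2,\eta_3)\|_{W^{k,4/3}}\le C_k\sum_i\|\eta_i\|_{W^{k,4}}\prod_{j\ne i}\|\eta_j\|_{L^4}.
\end{equation}
So the contraction principle solves \eqref{eq:eta}, with data at either end, on every interval on which the free wave is small in $L^4_{t,x'}$. On every interval on which a solution is small in $L^4_{t,x'}$, the same estimates give uniqueness, persistence of $H^k$-regularity, and stability in $X^1$ under small changes of the data in $H^1$. For a dispersive solution, finitely many such intervals cover $[0,\infty)$. This proves everything except existence in part~2.

Given $\eta_+$, we first solve on $[T,\infty)$ with $T$ large. Since $H^1\subset L^4$, the local existence time depends only on the $H^1$-norm. The energy
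\[
\frac12\int_{\R^2}\Big(|\partial_tv|^2+\tfrac1{12}Q_2(\nabla^2v)+Q_2\big(\sym\nabla U+\tfrac\lambda2\nabla v\otimes\nabla v\big)\Big)dx'
\]
is conserved, as one sees by approximation with smooth solutions, and it bounds $\|\nabla\eta\|^2$. Moreover $|\frac d{dt}\|\eta\||\le C\|\eta\|_{L^6}^3\le C\|\nabla\eta\|^2\|\eta\|$. Thus the solution extends to $[0,T]$.
\end{proof}

Finally, for $\eta\in H^1(\R^2;\C)$ define $\nabla v$ by \eqref{eq:eta}, $\nabla U$ by $\Div N=0$, and $G$ by \eqref{eq:G}. The velocity, strain and gradient that plate theory predicts are
\[
\cY(\eta)=\Big((\omega_0^{1/2}\im\eta)\,e_3,\ \cE\big(\sym\nabla U+\tfrac\lambda2\nabla v\otimes\nabla v-x_3\nabla^2v\big)-\tfrac\lambda2G^TG,\ G\Big).
\]
The map $\cY\colon H^1(\R^2)\to L^2(\Omega)$ is the sum of a real linear part $\cY^\lin$ and a quadratic part of size $O(\|\eta\|_{L^4}^2)$. It is Lipschitz on bounded sets. If $\bar q$ is the solution of $\rho_0(\bar q)=0$ that belongs to a solution $\eta$ of \eqref{eq:eta}, then $Y_0\bar q=\cY(\eta)$.

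\section{Global Existence for Thin Plates}

\subsection{Main Result}\label{sec:main}

Recall that $Y_hu=(\partial_tu,\frac1h\sym\nabla_hu,\nabla_hu)$ and that $W$ satisfies the assumptions of Section~\ref{sec:prelim}, including \eqref{eq:convex}.

\begin{theorem}\label{thm:main}
Let $\theta\ge0$, let $m\ge4$ be an integer, and let $\eta$ be any dispersive solution of \eqref{eq:eta}. Put
\[
\eta^h(t)=e^{-it(\omega_h-\omega_0)}\eta(t).
\]
Then there is $h_0>0$ such that for every $0<h\le h_0$ the system \eqref{eq:3d} has a classical solution $y_h=(x',hx_3)+h^{1+\theta}u_h$ on $[0,\infty)\times\overline\Omega$, and
\begin{equation}\label{eq:conv}
\lim_{h\to0}\ \sup_{t\ge0}\big\|Y_hu_h(t)-\cY(\eta^h(t))\big\|=0 .
\end{equation}
There are solutions $u_h^\lin$ of the linearization of \eqref{eq:weak} at $u=0$, and constants $K_h$ with $hK_h\to0$, such that for almost all $t\ge0$
\begin{equation}\label{eq:bounds}
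\|Y_hu_h\|_m+\jt\|Y_hu_h\|_{m-2,\infty}+\jt\|Y_h(u_h-u_h^\lin)\|\le K_h .
\end{equation}
If the final state satisfies $\hat\eta_+\in C_c^\infty(\R^2\setminus\{0\})$ and $0<\sigma<\theta_*$, then $u_h$ can be chosen such that $K_h$ is independent of $h$ and
\begin{equation}\label{eq:rate}
\sup_{t\ge0}\big\|Y_hu_h(t)-\cY(\eta^h(t))\big\|\le Ch^\sigma .
\end{equation}
\end{theorem}

\begin{remark}\label{rem:main}
\begin{enumerate}
\item By Lemma~\ref{lem:vK} the final state $\eta_+\in H^1$ is arbitrary. One may instead prescribe initial values with $\nabla v(0)\in H^1$ and $\partial_tv(0)\in L^2\cap\dot H^{-1}$. For $\theta>0$ all of them are admissible. For $\theta=0$ it suffices that the scale invariant quantity $\|\nabla v(0)\|_{L^2}+\|\partial_tv(0)\|_{\dot H^{-1}}$ is small, whatever the energy.
\item By \eqref{eq:bounds}, $|\nabla_hy_h-\Id|\le h^{1+\theta}K_h\jt^{-1}$. So for small $h$ the deformations are injective and orientation preserving at all times.
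\item The conclusion cannot hold for all initial values that satisfy \eqref{eq:conv} at $t=0$, even if $\eta=0$. For genuinely nonlinear isotropic materials, John~\cite{John} found small compactly supported data in $\R^3$ whose solutions blow up. Scaled into a tiny ball inside the plate, they have arbitrarily small energy and blow up before they reach the faces.
\end{enumerate}
\end{remark}

\subsection{Estimates for the Remainder}\label{sec:remainder}

Let $u^a$ be an approximate solution and $P=\cD_hu^a$. The difference $w$ between an exact solution and $u^a$ has to solve an equation of the form
\begin{equation}\label{eq:w}
(\partial_t^2w,\varphi)+\big(D\Phi_h(P+\cD_hw)-D\Phi_h(P),\cD_h\varphi\big)=(f,\varphi)+(g,\cD_h\varphi)
\end{equation}
for all $\varphi$. In the next proposition $K$ may be arbitrarily large.

\begin{proposition}\label{prop:remainder}
For $m\ge4$ and $K\ge1$ there are $\mu\ge2$ and $\delta_0,h_0,C>0$ with the following property. Let $0<h\le h_0$ and $0<\delta\le\delta_0$, and let $P,f,g$ be smooth on $[0,\infty)\times\overline\Omega$ with
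\begin{equation}\label{eq:hyp}
\|P\|_{m+1,\infty}\le K\jt^{-1},\qquad\|(f,g)\|_{m+1}\le\delta\jt^{-\mu-2}.
\end{equation}
Then \eqref{eq:w} has a classical solution on $[0,\infty)$ with $\|Y_hw\|_m\le C\delta\jt^{-\mu}$.
\end{proposition}
\begin{proof}
Let $L\ge1$. We multiply $P,f,g$ by a fixed cut-off function of $x'/L$ supported in $|x'|<L$, and $f,g$ also by a fixed cut-off function of $t/L$ that vanishes for $t\ge L$. Both equal $1$ near the origin. We regard the results as functions on $\Omega_L$. They satisfy \eqref{eq:hyp} up to a factor depending only on $m$. By the appendix there is a smooth solution $w$ on $\Omega_L$, on a maximal interval backwards in time, with $w=0$ for $t\ge L$. For $t_0\ge0$ in this interval put
\[
\Lambda=\sup_{t\ge t_0}\jt^\mu\|Y_hw(t)\|_m .
\]
We claim that $\Lambda\le1$ and $\delta\le1$ imply
\begin{equation}\label{eq:boot}
\Lambda^2\le C\big(\delta^2+\delta\Lambda+\mu^{-1}\Lambda^2\big)
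\end{equation}
for small $h$, where $C$ is independent of $\mu\ge2$, $h$, $L$, $t_0$ and $\delta$.

Let $Z=\cD_hw$ and $H=D^2\Phi_h(P+Z)$. For $|\gamma|\le m$ write $w^\gamma=\partial_z^\gamma w$, and similarly for other functions. Put
\[
F=D\Phi_h(P+Z)-D\Phi_h(P)-D^2\Phi_h(0)Z,\qquad R_\gamma=F^\gamma-(H-D^2\Phi_h(0))Z^\gamma .
\]
By Taylor's formula, $F$ is bilinear in $(P,Z)$ and $Z$, with coefficients that are smooth in $(P,Z)$ uniformly in $h$. In $R_\gamma$ the terms with $m$ derivatives on $Z$ cancel. We have $\|P\|_{m+1,\infty}+\|Z\|_{m-2,\infty}\le C\jt^{-1}$. Since $m\ge4$, a product of derivatives of total order at most $m+1$ has at most one factor of order greater than $m-2$. Therefore
\begin{equation}\label{eq:comm}
\begin{gathered}
|F|_m+\|\partial_tR_\gamma\|\le C\jt^{-1}|Z|_m,\\
\|R_\gamma\|\le C\jt^{-1}|Z|_{m-1},\qquad\|\partial_tH\|_{L^\infty}\le C\jt^{-1}.
\end{gathered}
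\end{equation}
Integration from $t=\infty$ gives
\begin{equation}\label{eq:lower}
|w|_m+|Z|_{m-1}\le C\mu^{-1}\Lambda\jt^{1-\mu}.
\end{equation}

\emph{Step 1: Velocity and strain.} Differentiating \eqref{eq:w} we find
\[
(\partial_t^2w^\gamma,\varphi)+(HZ^\gamma+R_\gamma-g^\gamma,\cD_h\varphi)=(f^\gamma,\varphi).
\]
Take $\varphi=\partial_tw^\gamma$. Then
$e_\gamma=\frac12\|\partial_tw^\gamma\|^2+\frac12(HZ^\gamma,Z^\gamma)+(R_\gamma-g^\gamma,Z^\gamma)$
satisfies
\[
\frac d{dt}e_\gamma=(f^\gamma,\partial_tw^\gamma)+\tfrac12\big((\partial_tH)Z^\gamma,Z^\gamma\big)+\big(\partial_t(R_\gamma-g^\gamma),Z^\gamma\big).
\]
By \eqref{eq:hyp} and \eqref{eq:comm} the right-hand side is $O((\delta\Lambda+\Lambda^2)\jt^{-2\mu-1})$. Hence $e_\gamma\le C(\delta\Lambda+\mu^{-1}\Lambda^2)\jt^{-2\mu}$. By \eqref{eq:comm} and \eqref{eq:lower}, $|(R_\gamma-g^\gamma,Z^\gamma)|$ obeys the same bound. Moreover \eqref{eq:coercive} and \eqref{eq:Korn2} give
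\[
(HZ^\gamma,Z^\gamma)\ge(c_0-Ch^2)\|a_h(w^\gamma)\|^2-C\jt^{-1}\|w^\gamma\|\|a_h(w^\gamma)\| ,
\]
and the last term is controlled by \eqref{eq:lower}. For small $h$ we conclude that
\begin{equation}\label{eq:step1}
|\partial_tw|_m^2+|a_h(w)|_m^2\le C(\delta\Lambda+\mu^{-1}\Lambda^2)\jt^{-2\mu}.
\end{equation}

\emph{Step 2: Rotations.} Let $A\ge0$ be the self-adjoint operator in $L^2(\Omega_L)^3$ given by the form $(\cC_3a_h(u),a_h(u))$ on $H^1(\Omega_L)^3$. Let $\Pi$ be its spectral projection for $[0,1]$. Lemma~\ref{lem:Korn} says that $\|\ell^2u\|\le C\|A^{1/2}u\|$. The square root is operator monotone, so $\|\ell u\|\le C\|A^{1/4}u\|$. Thus \eqref{eq:Korn1} yields
\begin{equation}\label{eq:quarter}
\|\cD_hu\|\le C\big(\|A^{1/2}u\|+\|A^{1/4}\Pi u\|\big).
\end{equation}
We now read \eqref{eq:w} as an equation for $\partial_t^2+A$, with $g-F$ in place of $g$. For $\varphi\in L^2$ put $\varphi_\tau=A^{-1/4}\sin((\tau-t)A^{1/2})\Pi\varphi$, which is defined as $0$ on the kernel of $A$. Duhamel's formula reads
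\[
(A^{1/4}\Pi w^\gamma(t),\varphi)=\int_t^\infty\big[(f^\gamma,\varphi_\tau)+(g^\gamma-F^\gamma,\cD_h\varphi_\tau)\big]\,d\tau .
\]
We have $\|\varphi_\tau\|\le(\tau-t)^{1/2}\|\varphi\|$, and $\|\cD_h\varphi_\tau\|\le C\|\varphi\|$ by \eqref{eq:quarter}. So \eqref{eq:hyp} and \eqref{eq:comm} imply $\|A^{1/4}\Pi w^\gamma\|\le C(\delta+\mu^{-1}\Lambda)\jt^{-\mu}$. Together with \eqref{eq:step1} and \eqref{eq:quarter} this gives
\begin{equation}\label{eq:step2}
|Y_hw|_m^2\le C(\delta^2+\delta\Lambda+\mu^{-1}\Lambda^2)\jt^{-2\mu}.
\end{equation}

\emph{Step 3: Normal derivatives.} Write $Z=(a,G)$ and $d=ae_3$. For $j,l\in\{1,2\}$ and $i\in\{1,2,3\}$,
\begin{gather*}
\partial_3a_{jl}=\tfrac12(\partial_jG_{l3}+\partial_lG_{j3}),\qquad\partial_3G_{ij}=h\partial_jG_{i3},\\
G_{j3}=2hd_j-G_{3j},\qquad G_{33}=hd_3 .
\end{gather*}
Hence $\partial_3Z$ is a linear function of $\partial_3d$ and $\nabla Z$, with coefficients polynomial in $h$. At $h=0$, the vector $\partial_3d$ enters only the third row and column of $\partial_3a$. With $\Xi=\pi_h(D\Phi_h(P+Z)-D\Phi_h(P)-g)$, equation \eqref{eq:w} gives
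\[
\partial_3\Xi e_3=h^2(\partial_t^2w-f)-h(\partial_1\Xi e_1+\partial_2\Xi e_2).
\]
This is a linear system for $\partial_3d$. As $h\to0$ its matrix converges uniformly to the map $be_3\mapsto(\cC_3b)e_3$ on symmetric $b$ with $b''=0$, which is invertible. For small $h$ we can solve the system and obtain
\[
\partial_3Z=\mathcal M_h(P,\nabla_xP,Z)\,\big(Z,\nabla Z,\partial_t^2w,f,\nabla_xg\big),\qquad \partial_3\partial_tw=h\,\partial_tGe_3 .
\]
The matrix function $\mathcal M_h$ is smooth, uniformly in $h$. Apply to these identities a derivative of order at most $m-1$ that contains $j$ normal derivatives. Each resulting term on the right is a bounded function times one derivative of $(Y_hw,f,g)$ of order at most $m$. If this is a derivative of $Y_hw$, it contains at most $j$ normal derivatives. Induction on $j$ therefore gives
\[
\|Y_hw\|_m\le C\big(|Y_hw|_m+\|(f,g)\|_m\big).
\]
With \eqref{eq:step2} this proves \eqref{eq:boot}.

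\emph{Step 4: Conclusion.} Fix $\mu$ so large that $C\mu^{-1}\le\frac12$ in \eqref{eq:boot}. Then $\Lambda\le1$ implies $\Lambda\le C'\delta\le\frac12$ if $\delta_0$ is small. As $\Lambda$ is continuous in $t_0$ and vanishes for $t_0\ge L$, this bound holds on the whole interval of existence. By the continuation criterion in the appendix, $w$ exists down to $t=0$. The bound is uniform in $L$, and \eqref{eq:lower} controls $w$ itself. So along a sequence $L\to\infty$ the solutions converge in $C^2_{\rm loc}([0,\infty)\times\overline\Omega)$. The limit solves \eqref{eq:w} on $\Omega$, and the estimate passes to it by weak lower semicontinuity.
\end{proof}

\subsection{Approximate Solutions for Large Times}\label{sec:WKB}

In this subsection $\hat\eta_+\in C_c^\infty(\R^2\setminus\{0\})$ and $0<\beta<\theta_*$ are fixed. For small $h\ge0$ consider the Lamb wave
\begin{equation}\label{eq:qlin}
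q_h^\lin=\re\frac1{2\pi}\int_{\R^2}e^{i(x'\cdot\xi-t\omega_h(\xi))}\,r_h(-\omega_h(\xi),\xi)\,\omega_0(\xi)^{-1/2}\hat\eta_+(\xi)\,d\xi .
\end{equation}
By Lemma~\ref{lem:Lamb} it solves the linearized equations exactly.

\begin{proposition}\label{prop:WKB}
For every integer $M\ge4$ there are $h_1>0$ and smooth functions $q_h=(v_h,U_h,d_h)$ on $[1,\infty)\times\overline\Omega$, $0\le h\le h_1$, such that for every $k$ the residual $\rho_h(q_h)$ has a representation with
\begin{equation}\label{eq:WKBres}
\|(\rho_v,\tilde f,\tilde g,\rho_d)\|_k\le Ct^{-M},
\end{equation}
and
\begin{gather}
\|\cJ_hq_h\|_k\le C,\qquad\|\cJ_hq_h\|_{k,\infty}\le c_kt^{-1}+Ct^{-2},\label{eq:WKBsize}\\
\|\cJ_h(q_h-q_h^\lin)\|_k\le Ct^{-1},\qquad\|\cJ_hq_h-\cJ_0q_0\|_k\le C(h^\beta+h^2t).\label{eq:WKBclose}
\end{gather}
The constants are independent of $h$ and $t$, and $c_k$ is also independent of $M$.
\end{proposition}

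We first define the phase and the classes of amplitudes. Choose compact annuli $\mathcal K\subset\operatorname{int}\mathcal K'$ in $\R^2\setminus\{0\}$ with $\operatorname{supp}\hat\eta_+\subset\operatorname{int}\mathcal K$. By \eqref{eq:convex}, $\nabla\omega_0$ is a diffeomorphism of $\R^2\setminus\{0\}$. Let
\[
\Gamma=\{(t,x'):t\ge1,\ x'/t\in\nabla\omega_0(\mathcal K)\}.
\]
For small $h$ and $(t,x')$ in a conic neighbourhood of $\Gamma$, the equation $\nabla\omega_h(\xi)=x'/t$ has a unique solution $\xi_h=\xi_h(x'/t)$ in $\mathcal K'$. It is smooth in $(h,x'/t)$ and even in $h$. The phase
\[
\psi=\psi_h=x'\cdot\xi_h-t\omega_h(\xi_h)
\]
is homogeneous of degree one in $z$, and $\nabla_z\psi=(-\omega_h(\xi_h),\xi_h)$.

For $k\ge1$ let $S^k$ be the class of families $b=(b_h)_{0\le h\le h_1}$ of smooth functions on $[1,\infty)\times\overline\Omega$ such that, for every $\partial=\partial_3^j\partial_z^\gamma$,
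\begin{equation}\label{eq:S}
\|\partial b_h\|+t^{-\beta}\||\nabla|^{-\beta}\partial b_h\|+h^{-\beta}\|\partial(b_h-b_0)\|\le C_{j,\gamma}\,t^{1-k-|\gamma|}.
\end{equation}
The last term on the left is omitted for $h=0$, and $h_1$ will be decreased finitely many times. From $\|f\|_{L^\infty(\R^2)}^2\le C\|f\|_{L^2}\|\nabla^2f\|_{L^2}$ we get
\begin{equation}\label{eq:Spoint}
|\partial b_h|+h^{-\beta}|\partial(b_h-b_0)|\le C_{j,\gamma}\,t^{-k-|\gamma|}.
\end{equation}
Together with \eqref{eq:low} this shows $S^k\cdot S^l\subset S^{k+l}$. The derivatives $\partial_z$ map $S^k$ to $S^{k+1}$, and $\int_t^\infty$ maps $S^{k+1}$ to $S^k$ if $k\ge2$. The class $S^k$ is preserved by $J$, $J^*$, integration over $I$ and multipliers of order zero. It is also preserved by multiplication with $h$ and, because of \eqref{eq:Phi}, with Taylor coefficients of $\Phi_h$.

Let $S_c^k$ consist of the elements of $S^k$ supported in $\Gamma\times\overline I$. For such families \eqref{eq:S} and \eqref{eq:Spoint} are equivalent. A \emph{profile of order $k$} is a finite sum $\sum_ne^{in\psi}b^n$ with $b^{-n}=\overline{b^n}$, $b^0\in S^k$ and $b^n\in S_c^k$ for $n\ne0$. Orders add under multiplication, and $\partial_z$ preserves the order.

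The next lemma treats the non-oscillating terms. Let $\mathcal Z^k$ be the set of $(\rho_v,\Div\tilde g,\rho_d)$ with $\rho_v\in S^{k+1}$ and $\tilde g,\rho_d\in S^k$. Note that $B_h^*S^k\subset\mathcal Z^k$. We write $\cL_h$ also for the linear part of the operator $\rho_h$.

\begin{lemma}\label{lem:mean}
For $k\ge2$ and $\rho\in\mathcal Z^k$ there is $q$ with $\cJ_hq\in S^k$ and $\cL_hq+\rho\in\mathcal Z^{k+1}$.
\end{lemma}
\begin{proof}
Suppose $\cJ_hq\in S^k$. Let $b$ be the symmetric matrix with $b''=\sym\nabla U$ and $be_3=d$, and let $S=\cC_3b$. By \eqref{eq:strain} the strain of $L_hq$ differs from $b$ by an element of $S^{k+1}$. Also $\partial_t^2L_hq\in S^{k+1}$. Hence, modulo $\mathcal Z^{k+1}$,
\[
\cL_hq\equiv\Big(\partial_t^2v,\ \ h^2\partial_t^2U-\Div\int_IS''\,dx_3,\ \ (2S_{13},2S_{23},S_{33})\Big).
\]
We make the right-hand side equal to $-\rho$. For the first component take $\partial_tv=\int_t^\infty\rho_v\,d\tau$ and $\nabla v=-\int_t^\infty\nabla\partial_tv\,d\tau$. Both are in $S^k$, and they determine $v$ up to a constant. The third component is solved by $b=\cE\sym\nabla U+b^1$, where $b^1\in S^k$ is a linear function of $\rho_d$ with $(b^1)''=0$. The second component then becomes
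\[
h^2\partial_t^2U+\cA U=\Div g,\qquad\cA=-\Div\cC_2\sym\nabla,
\]
with a given $g\in S^k$. The symbol of $\cA$ is a positive definite matrix, homogeneous of degree two. So $\kappa=\cA^{-1/2}\Div g\in S^k$. For $h=0$ we take $\cA^{1/2}U=\kappa$. For $h>0$ we take
\begin{align*}
\cA^{1/2}U(t)&=\kappa(t)+\int_0^\infty\cos(\tau\cA^{1/2}/h)\,\partial_t\kappa(t+\tau)\,d\tau,\\
h\partial_tU(t)&=\int_0^\infty\sin(\tau\cA^{1/2}/h)\,\partial_t\kappa(t+\tau)\,d\tau .
\end{align*}
Differentiation shows that these formulas are consistent and solve the equation. They determine $\nabla U$ and $\partial_tU$, hence $U$ up to a constant.

The two integrals obey the bounds for the first two terms in \eqref{eq:S}, because $k-\beta>1$. It remains to bound their $L^2$-norms by $Ch^\beta t^{1-k}$. Derivatives commute with the formulas and are treated in the same way. The frequencies $|\xi|\le h/t$ contribute at most
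\[
(h/t)^\beta\int_t^\infty\||\nabla|^{-\beta}\partial_t\kappa\|\,d\tau\le Ch^\beta t^{1-k}.
\]
For $|\xi|>h/t$ we integrate by parts in $\tau$ and use $h/|\xi|\le h^\beta t^{1-\beta}|\xi|^{-\beta}$. This gives the bound
\[
Ch^\beta t^{1-\beta}\Big(\||\nabla|^{-\beta}\partial_t\kappa(t)\|+\int_t^\infty\||\nabla|^{-\beta}\partial_t^2\kappa\|\,d\tau\Big)\le Ch^\beta t^{1-k}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:WKB}]
We omit the index $h$ on $\cL,\cR,r,s$. Lower indices $j,l\in\{0,1,2\}$ on them denote derivatives in $\zeta$, and repeated indices are summed.

\emph{Step 1: The transport equation.} For $b\in S_c^k$ the Leibniz rule gives
\begin{equation}\label{eq:expand}
e^{-in\psi}\cL(e^{in\psi}b)\equiv\cL(n\nabla_z\psi)b-i\big(\cL_j\partial_jb+\tfrac n2(\partial_j\partial_l\psi)\cL_{jl}b\big)\pmod{S_c^{k+2}},
\end{equation}
with all symbols evaluated at $n\nabla_z\psi$. The second term is in $S_c^{k+1}$. Take $n=1$ and $b=\alpha r$, where $\alpha\in S_c^k$ is scalar and $r=r(\nabla_z\psi)$. Then the first term vanishes, since $s(\nabla_z\psi)=0$. Differentiate $\cL r=se_v$ once and twice in $\zeta$ and pair with $r$. At $\zeta=\nabla_z\psi$ this yields
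\[
\langle\cL_jr,r\rangle=s_j,\qquad\langle\cL_{jl}r+\cL_jr_l+\cL_lr_j,r\rangle=s_{jl}.
\]
So the pairing of the second term in \eqref{eq:expand} with $r$ equals $-i(V\cdot\nabla_z\alpha+\frac12\alpha\Div_zV)$, where $V=(\nabla_\zeta s)(\nabla_z\psi)$. From $s(-\omega_h(\xi),\xi)=0$ we get $V=c\,(1,x'/t)$. The factor $c=2\omega_0(\xi_h)+O(h)$ is nonzero and depends only on $h$ and $x'/t$. Hence $\Div_zV=2c/t$, and
\begin{equation}\label{eq:transport}
\big\langle e^{-i\psi}\cL(e^{i\psi}\alpha r),r\big\rangle\equiv-ic\,\mathcal T\alpha\pmod{S_c^{k+2}},\qquad\mathcal T=\partial_t+\frac{x'}t\cdot\nabla+\frac1t .
\end{equation}
For $k\ge2$ and $f\in S_c^{k+1}$, the equation $\mathcal T\alpha=f$ has the solution
\[
\alpha(z)=-t\int_1^\infty\tau f(\tau z)\,d\tau\in S_c^k .
\]

\emph{Step 2: The leading term.} Let $q^{\rm lead}=2\re(e^{i\psi}\alpha r)$ with
\[
\alpha=-\frac i{2t}\big[(\det D^2\omega_h)^{-1/2}\omega_0^{-1/2}\hat\eta_+\big](\xi_h(x'/t)).
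\]
For small $h$ we have $\alpha\in S_c^1$, and $\mathcal T\alpha=0$. By the method of stationary phase, $q^{\rm lead}$ is the leading term of \eqref{eq:qlin}. The error and its derivatives are $O(t^{-2})$ for $|x'|\le Ct$ and decrease rapidly in $|x'|$ elsewhere, uniformly in $h$. Thus
\begin{equation}\label{eq:statphase}
\|q^{\rm lead}-q_h^\lin\|_k\le Ct^{-1}.
\end{equation}

\emph{Step 3: Induction.} Let $\hat\rho(q)$ be the residual with $D\Phi_h$ replaced by its Taylor polynomial of degree $M$ at $0$. We consider finite real sums
\begin{equation}\label{eq:ansatz}
q=q^{\rm lead}+q^0+\sum_{n\ne0}e^{in\psi}q^n,\qquad\cJ_hq^0\in S^2,\quad q^n\in S_c^2\ \ (n\ne0).
\end{equation}
Then $B_hq$ is a profile of order $1$, and $\hat\rho(q)=\sum_ne^{in\psi}\rho^n$. We claim that for every $k\ge2$ there is such a $q$ with
\begin{equation}\label{eq:ind}
\rho^0\in\mathcal Z^k,\qquad\rho^n\in S_c^k\ \ (n\ne0),\qquad\langle\rho^1,r\rangle\in S_c^{k+1}.
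\end{equation}
For $k=2$ take $q=q^{\rm lead}$. Its linear terms are covered by Step~1. Its quadratic terms have order $2$ and contain only the harmonics $0$ and $\pm2$. All other terms have order $3$.

Assume \eqref{eq:ind}. We add the following terms, and the complex conjugates of the oscillating ones:
\begin{itemize}
\item for $n=0$, the function given by Lemma~\ref{lem:mean} for $\rho^0$;
\item for $n=1$, the function $-e^{i\psi}\cR(\nabla_z\psi)\rho^1$;
\item for $n\ge2$, the function $-e^{in\psi}\cL(n\nabla_z\psi)^{-1}\rho^n$.
\end{itemize}
Only finitely many $n$ occur. For $n\ge2$ we have $s(n\nabla_z\psi)=(n^4-n^2)\omega_0(\xi_h)^2+O(h)\ne0$, so the inverse exists for small $h$ by \eqref{eq:Schur}. These additions change $B_hq$ by a profile of order $k$. Hence they change the nonlinear terms by $B_h^*$ of a profile of order $k+1$. By \eqref{eq:Schur}, \eqref{eq:expand} and \eqref{eq:ind}, the new residual satisfies $\rho^0\in\mathcal Z^{k+1}$ and $\rho^n\in S_c^{k+1}$ for $n\ne0$.

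With this new $\rho^1$ we solve $ic\,\mathcal T\alpha=\langle\rho^1,r\rangle$ for $\alpha\in S_c^k$ and add $2\re(e^{i\psi}\alpha r)$. The linear terms change by order $k+1$ in the harmonics $\pm1$. The quadratic interaction with $q^{\rm lead}$ has order $k+1$ and contains only the harmonics $0$ and $\pm2$. All other new terms have order $k+2$, as $k\ge2$. In view of \eqref{eq:transport} we obtain \eqref{eq:ind} for $k+1$.

\emph{Step 4: The estimates.} Let $q_h$ satisfy \eqref{eq:ind} with $k=M+1$. The bounds \eqref{eq:WKBsize} follow from \eqref{eq:ansatz}, with $c_k$ determined by $q^{\rm lead}$. The first bound in \eqref{eq:WKBclose} follows from \eqref{eq:statphase}. The second follows from \eqref{eq:S}, because $\cJ_hq_h$ is a profile of order $1$, and $\psi_h-\psi_0$ and its derivatives are $O(h^2t)$ on $\Gamma$.

It remains to prove \eqref{eq:WKBres}. The difference $\rho_h(q_h)-\hat\rho(q_h)$ is $B_h^*$ of a Taylor remainder, which is $O(t^{-M})$ in every norm $\|\cdot\|_k$ by \eqref{eq:WKBsize}. So it has a representation as required, and so does $\rho^0$. The terms $e^{in\psi}\rho^n$ with $n\ne0$ are $O(t^{-M})$ as well, but their $U$-components have to be put in the right form. As in \eqref{eq:rhoU},
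\[
e^{in\psi}\rho_U^n=h^2\partial_t^2(e^{in\psi}U^n)-\Div(e^{in\psi}\Sigma^n)\qquad\text{with }U^n,\Sigma^n\in S_c^1 .
\]
Let $\chi(\xi)$ be a radial cut-off that equals $1$ near $0$ and is supported in a disc disjoint from $\mathcal K'$. We take
\[
\tilde f=h\chi\,\partial_t^2(e^{in\psi}U^n),\qquad\tilde g=\nabla\Delta^{-1}(1-\chi)(e^{in\psi}\rho_U^n)-\chi(e^{in\psi}\Sigma^n).
\]
The first term of $\tilde g$ is $O(t^{-M})$. For $\xi\in\operatorname{supp}\chi$ the gradient $n\xi_h-\xi$ of $n\psi-x'\cdot\xi$ is bounded away from zero. So integration by parts in the Fourier transform shows that the other two terms decay faster than any power of $t$.
\end{proof}

\subsection{Matching and Proof of Theorem~\ref{thm:main}}\label{sec:matching}

We still assume $\hat\eta_+\in C_c^\infty(\R^2\setminus\{0\})$. Let $\bar q=(v,U,d)$ be the solution of $\rho_0(\bar q)=0$ that belongs to the dispersive solution $\eta$. By Lemma~\ref{lem:vK} and the equation, $\|\cJ_0\bar q\|_k\le C_k$ for all $t\ge0$ and all $k$.

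\begin{lemma}\label{lem:compare}
The function $q_0$ of Proposition~\ref{prop:WKB} satisfies $\|\cJ_0(\bar q-q_0)\|_k\le Ct^{2-M}$ for all $k$ and $t\ge1$. Moreover, for $t\ge0$,
\begin{equation}\label{eq:decay}
\|\cJ_0\bar q\|_{k,\infty}\le C_k\jt^{-1},\qquad\|e^{it\omega_0}\eta(t)-\eta_+\|_{H^1}\le C\jt^{-1}.
\end{equation}
\end{lemma}
\begin{proof}
In this proof $O(\cdot)$ refers to all norms $\|\cdot\|_k$. By \eqref{eq:rho0} and \eqref{eq:WKBres} with $h=0$, the functions $d_0$ and $\nabla U_0$ are given in terms of $v_0$ by the same formulas as for an exact solution, up to $O(t^{-M})$. Consequently
\[
\partial_t^2v_0+\omega_0^2v_0=\lambda\Div(N(\nabla v_0)\nabla v_0)+\tilde\rho,\qquad\tilde\rho=O(t^{-M}).
\]
Let $w=v-v_0$. By Lemma~\ref{lem:vK} and \eqref{eq:WKBclose}, $v$ and $v_0$ approach the same free wave, so $(\partial_tw,\nabla^2w)\to0$ in $L^2$ as $t\to\infty$. Therefore
\[
\nabla w(t)=\int_t^\infty\nabla\frac{\sin((\tau-t)\omega_0)}{\omega_0}\Big[\lambda\Div\big(N(\nabla v)\nabla v-N(\nabla v_0)\nabla v_0\big)-\tilde\rho\Big]d\tau .
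\]
The multiplier $\nabla\omega_0^{-1}\Div$ has order zero, so \eqref{eq:Str} and \eqref{eq:tri} apply to the cubic terms. For $\tilde\rho$ we use $|\xi||\sin(\tau\omega_0)|/\omega_0\le C\tau^{1/2}$. With all norms taken over $(t,\infty)$ we get
\[
\|\nabla w\|_{X^k}\le C\big(\|\nabla v\|^2_{L^4W^{k,4}}+\|\nabla v_0\|^2_{L^4W^{k,4}}\big)\|\nabla w\|_{X^k}+Ct^{2-M}.
\]
By \eqref{eq:WKBsize}, $\|\nabla v_0(t)\|_{W^{k,4}}\le Ct^{-1/2}$. So all norms are finite, and the bracket tends to zero as $t\to\infty$. Hence $\|\nabla w\|_{X^k}\le Ct^{2-M}$ for every $k$. Duhamel's formula for $\partial_tw$ now gives the same bound for $\partial_tw$. The equations give it for higher time derivatives, and then for $\nabla(U-U_0)$ and $d-d_0$. This proves the first assertion.

Taking $M=4$ and using \eqref{eq:WKBsize}, we obtain the first bound in \eqref{eq:decay}. It implies $\|\cN(\eta)\|_{H^1}\le C\|\nabla v\|_{W^{1,6}}^3\le C\jt^{-2}$, and the second bound follows by integration.
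\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In Steps 1--3 we assume $\hat\eta_+\in C_c^\infty(\R^2\setminus\{0\})$ and fix $\sigma<\beta<\theta_*$.

\emph{Step 1: An approximate solution on $[0,\infty)$.} Since $\partial_tU$ need not be in $L^2$, we remove the lowest frequencies of $U$. With $\chi$ as above let
\[
\bar q_h=\big(v,(1-\chi(\cdot/h))U,d\big).
\]
All derivatives of $\nabla v\otimes\nabla v$ are bounded in $L^1\cap L^2$, so $\||\nabla|^{-\beta}\nabla U\|_k\le C$ by \eqref{eq:low}. Both $|\chi(\xi/h)|$ and $h|\xi|^{-1}|1-\chi(\xi/h)|$ are at most $C(h/|\xi|)^\beta$. Hence
\begin{equation}\label{eq:cut}
\|\cJ_h\bar q_h-\cJ_0\bar q\|_k\le Ch^\beta\qquad\text{for all }t\ge0 .
\end{equation}
Let $M\ge4$, to be chosen below, let $q_h$ be given by Proposition~\ref{prop:WKB}, and put $T=h^{-1/(M-2)}$. For small $h$ we have $T+2\le h^{-1}$. By \eqref{eq:WKBclose} and Lemma~\ref{lem:compare},
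\begin{equation}\label{eq:overlap}
\|\cJ_hq_h-\cJ_0\bar q\|_k\le C(h^\beta+h^2t+t^{2-M})\le Ch^\beta\qquad\text{for }T\le t\le h^{-1}.
\end{equation}
Let $\vartheta$ be a fixed smooth function of $t-T$ that vanishes for $t\le T$ and equals $1$ for $t\ge T+1$. We glue the time derivatives, defining $q^a$ on $[0,\infty)$ by
\[
\partial_tq^a=\vartheta\,\partial_tq_h+(1-\vartheta)\partial_t\bar q_h,\qquad q^a=q_h\ \text{ for }t\ge T+1 .
\]
Let $F=\cJ_h(q_h-\bar q_h)$, which is $O(h^\beta)$ on $[T,T+1]$ by \eqref{eq:cut} and \eqref{eq:overlap}. The components $\partial_tv$ and $h\partial_tU$ of $\cJ_h(q^a-\bar q_h)$ are those of $\vartheta F$. The other components are those of $F(T+1)-\int_t^{T+1}\vartheta\,\partial_tF\,d\tau$. Consequently, for every $k$,
\begin{equation}\label{eq:qa}
\|\cJ_hq^a-\cJ_0\bar q\|_k\le Ch^\beta\qquad\text{for }0\le t\le h^{-1}.
\end{equation}

\emph{Step 2: Choice of the parameters.} Let $P=B_hq^a$, and consider only $M$ with $\beta(M-2)>1$, so that $h^\beta T\to0$. We use \eqref{eq:decay} and \eqref{eq:qa} for $t\le T+1$, and \eqref{eq:WKBsize} for $t\ge T+1$. With \eqref{eq:YJ} they show that there is $K$, \emph{independent of $M$}, such that
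\[
\|P\|_{m+1,\infty}\le\|Y_hq^a\|_{m+1,\infty}\le K\jt^{-1}\qquad\text{for all }t\ge0,
\]
provided $h$ is small depending on $M$. Let $\mu$ be the exponent that Proposition~\ref{prop:remainder} assigns to $m$ and $K$. Now fix $M$ so large that $(\mu+2)/(M-2)\le\beta-\sigma$. Then $h^\beta T^{\mu+2}\le h^\sigma$ and $M\ge\mu+2$.

On $[0,T+2]$, Lemma~\ref{lem:rep} and \eqref{eq:qa} give a representation of $\rho_h(q^a)$ whose norm $\|\cdot\|_{m+1}$ is at most $Ch^\beta\le Ch^\sigma\jt^{-\mu-2}$. On $[T+1,\infty)$, \eqref{eq:WKBres} gives one of norm at most
\[
Ct^{-M}\le CT^{\mu+2-M}t^{-\mu-2}\le Ch^\sigma\jt^{-\mu-2}.
\]
We join the two by a partition of unity in $t$. By Lemma~\ref{lem:rep}, $L_hq^a$ then solves \eqref{eq:weak} with a right-hand side $-(f,\varphi)-(g,\cD_h\varphi)$, where \eqref{eq:hyp} holds with $\delta=Ch^\sigma$. For small $h$, Proposition~\ref{prop:remainder} provides $w$ such that
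\begin{equation}\label{eq:uh}
u_h=L_hq^a+w\ \text{ solves \eqref{eq:weak} on }[0,\infty),\qquad\|Y_hw\|_m\le Ch^\sigma\jt^{-2}.
\end{equation}
With $u_h^\lin=L_hq_h^\lin$, the bound \eqref{eq:bounds} follows from the above and from \eqref{eq:WKBsize}, \eqref{eq:WKBclose}, with a constant independent of $h$.

\emph{Step 3: The error estimate.} For $t\le h^{-1}$, \eqref{eq:YJ} and \eqref{eq:qa} give $\|Y_hq^a-\cY(\eta)\|\le Ch^\beta$. Moreover, by \eqref{eq:omega},
\begin{equation}\label{eq:phase}
\|\eta^h(t)-\eta(t)\|_{H^1}\le Ch^2t\|\eta(t)\|_{H^5}\le Ch^2t .
\end{equation}
Thus $\|Y_hq^a-\cY(\eta^h)\|\le Ch^\beta$ for $t\le h^{-1}$.

Now let $t\ge h^{-1}$. By \eqref{eq:WKBclose}, $\|Y_h(q^a-q_h^\lin)\|\le Ch$. By \eqref{eq:qlin}, $Y_hq_h^\lin$ is the real part of a multiplier applied to $e^{-it\omega_h}\eta_+$. This multiplier is smooth in $(h,\xi)$ on the support of $\hat\eta_+$, and for $h=0$ it produces $\cY^\lin$. Hence $\|Y_hq_h^\lin-\cY^\lin(e^{-it\omega_h}\eta_+)\|\le Ch$. The quadratic part of $\cY(e^{-it\omega_h}\eta_+)$ is bounded by $C\|e^{-it\omega_h}\eta_+\|_{L^4}^2\le C/t$. Finally, \eqref{eq:decay} gives $\|e^{-it\omega_h}\eta_+-\eta^h(t)\|_{H^1}\le C/t$. So $\|Y_hq^a-\cY(\eta^h)\|\le Ch$ for $t\ge h^{-1}$. Together with \eqref{eq:uh} this proves \eqref{eq:rate}.

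\emph{Step 4: General final states.} Let $\eta$ be any dispersive solution. Choose $\eta_{+,j}\to\eta_+$ in $H^1$ with $\hat\eta_{+,j}\in C_c^\infty(\R^2\setminus\{0\})$, and let $\eta_j$ be the corresponding dispersive solutions. By Lemma~\ref{lem:vK}, $\eta_j\to\eta$ in $L^\infty(0,\infty;H^1)$. The phase correction is unitary on $H^1$, so $\cY(\eta_j^h)\to\cY(\eta^h)$ in $L^2$ uniformly in $h$ and $t$. Choose $h_j\searrow0$ such that, for $h\le h_j$, the solution constructed above for $\eta_j$ exists, and both its error in \eqref{eq:rate} and $hK_h$ are at most $1/j$. For $h_{j+1}<h\le h_j$ let $u_h$ be this solution. Then \eqref{eq:conv} and \eqref{eq:bounds} hold.
\end{proof}

\section{The Time Scale of Plate Theory}\label{sec:scale}

Since $|\hat\eta^h|=|\hat\eta|$, the correction in Theorem~\ref{thm:main} changes only the phases of the Fourier modes. We now determine when it can be omitted.

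\begin{theorem}\label{thm:scale}
Let $\eta$ and $u_h$ be as in Theorem~\ref{thm:main}, and let $T_h>0$. If $h^2T_h\to0$, then
\begin{equation}\label{eq:plain}
\lim_{h\to0}\ \sup_{0\le t\le T_h}\|Y_hu_h(t)-\cY(\eta(t))\|=0 .
\end{equation}
In the situation of \eqref{eq:rate}, the error at time $t$ is at most $C(h^\sigma+h^2t)$. Conversely, if $Q_3$ is isotropic and $\eta\ne0$, then \eqref{eq:plain} implies $h^2T_h\to0$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:vK} the set $\{e^{it\omega_0}\eta(t):t\ge0\}$ is precompact in $H^1$. If $h^2T_h\to0$, then \eqref{eq:omega} shows that $e^{-it(\omega_h-\omega_0)}\to1$ locally uniformly in $\xi$ and uniformly in $t\le T_h$. Hence $\sup_{t\le T_h}\|\eta^h-\eta\|_{H^1}\to0$, and \eqref{eq:plain} follows from \eqref{eq:conv}. The quantitative statement follows from \eqref{eq:rate} and \eqref{eq:phase}.

Now let $Q_3$ be isotropic, with shear wave speed $c_s$ and Poisson ratio $\nu\in(-1,\frac12)$. For small $|\xi|$, $\omega_1(\xi)$ is the fundamental antisymmetric branch of the Rayleigh-Lamb equation~\cite{Lamb}. Put $p=\omega_1^2/(c_s^2|\xi|^2)$, $\varepsilon=|\xi|^2/4$ and $\phi(s)=\tanh(\sqrt s)/\sqrt s$. Then this equation reads
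\[
4(1-p)\,\phi\big(\varepsilon(1-p)\big)=(2-p)^2\,\phi\big(\varepsilon(1-\tfrac{1-2\nu}{2-2\nu}\,p)\big).
\]
Inserting $\phi(s)=1-\frac s3+\frac{2s^2}{15}-\dots$ gives the classical expansion (cf.~\cite{GKN})
\[
p=\frac{2\varepsilon}{3(1-\nu)}\Big(1-\frac{17-7\nu}{15(1-\nu)}\,\varepsilon+O(\varepsilon^2)\Big).
\]
Therefore, for every $\xi$,
\[
\frac{\omega_h(\xi)-\omega_0(\xi)}{h^2}\ \to\ -\varpi(\xi),\qquad\varpi(\xi)=\frac{17-7\nu}{120(1-\nu)}\,|\xi|^2\omega_0(\xi).
\]
The first component of $\cY(\eta)$ is $(\omega_0^{1/2}\im\eta)e_3$, and its strain $a$ satisfies $\int_Ix_3a''\,dx_3=-\frac1{12}\nabla^2v$. So $\|\cY(\eta_1)-\cY(\eta_2)\|\ge c\|\nabla(\eta_1-\eta_2)\|$. For fixed $\tau>0$, \eqref{eq:conv} and dominated convergence now give
\[
\liminf_{h\to0}\big\|(Y_hu_h-\cY(\eta))(\tau h^{-2})\big\|\ge c\,\big\||\xi|(e^{i\tau\varpi}-1)\hat\eta_+\big\|_{L^2(\R^2)} .
\]
The right-hand side is positive, because $\eta_+\ne0$ by Lemma~\ref{lem:vK}. Thus \eqref{eq:plain} fails if $h^2T_h\ge\tau$ along a sequence $h\to0$.
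\end{proof}

\appendix
\section{Classical Solutions for Fixed $h>0$}

We use the following special case of the theorem of Koch~\cite{Koch}. It is formulated there for smooth bounded domains. It applies to the compact manifold $\overline{\Omega_L}$ as well, see \cite[Appendix]{AMM1}. In fact $\overline{\Omega_L}$ is diffeomorphic to a closed tubular neighbourhood of a torus in $\R^3$.

\begin{theorem}[Koch]
Let $\mathcal U\subset\R^{3\times3}$ be open. Let $\mathcal W(t,x,F)$ and $f(t,x)$ be smooth for $t\in[t_1,t_2]$, $x\in\overline{\Omega_L}$ and $F\in\mathcal U$. Assume that for every $t$ and every $w\in C^1(\overline{\Omega_L})^3$ whose gradient takes values in $\mathcal U$ there are $c,C>0$ with
\[
\int_{\Omega_L}D_F^2\mathcal W(t,x,\nabla_xw)(\nabla_x\varphi,\nabla_x\varphi)\,dx\ge c\|\varphi\|_{H^1}^2-C\|\varphi\|_{L^2}^2\quad\text{for all }\varphi\in H^1(\Omega_L)^3 .
\]
Then the problem
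\[
\partial_t^2w-\Div_xD_F\mathcal W(t,x,\nabla_xw)=f,\qquad D_F\mathcal W(t,x,\nabla_xw)e_3|_{\partial\Omega_L}=0
\]
has a unique smooth local solution for all smooth data at $t_1$ that have gradient in $\mathcal U$ and satisfy the compatibility conditions of all orders. It can be continued as long as $\nabla_xw$ stays in a compact subset of $\mathcal U$ and $\int\|\nabla_{t,x}^2w\|_{L^\infty}\,dt$ stays finite.
\end{theorem}

In the proof of Proposition~\ref{prop:remainder} we apply this with time reversed, with zero data at $t=L+1$, and with
\[
\mathcal W(t,x,\nabla_xw)=\Phi_h(P+\cD_hw)-\big(D\Phi_h(P)+g\big)\cdot\cD_hw .
\]
The set $\mathcal U$ is defined by $|\cD_hw|<R_0$. Here $R_0$ is twice the constant of the embedding $H^2(\Omega_L)\subset L^\infty(\Omega_L)$, which can be taken independent of $L\ge1$. For small $h$ the coercivity assumption follows from \eqref{eq:coercive} and \eqref{eq:Korn2}. The compatibility conditions hold because $f$ and $g$ vanish for $t\ge L$. The bound $\Lambda\le1$ implies both conditions for continuation.

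\end{document}
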